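\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\NN}{\mathbb N}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Positive entropy and dense orbits for non-maximal diagonal actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

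\begin{abstract}
Let $n$ be an odd prime and let $T$ be a diagonal subgroup of $\SL_n(\RR)$ of rank at least two. We show that Haar measure is the only $T$-ergodic measure of positive entropy on $\SL_n(\RR)/\SL_n(\ZZ)$, unless $T$ lies in a product of two smaller special linear groups, in which case there are others. On the compact quotients given by division algebras there is no exception. For the full diagonal group, the first statement is a theorem of Einsiedler, Katok and Lindenstrauss. As an application, if no mass escapes, then almost every point of a positive entropy measure for one diagonal map has a dense orbit under a second one.
\end{abstract}

\maketitle

\section{Introduction}

Let $G=\SL_n(\RR)$, let $A\subset G$ be the group of positive diagonal matrices, and let $X=G/\Gamma$ for a lattice $\Gamma$, with Haar probability measure $\mu_X$. A nontrivial $a\in A$ has many nondense orbits, and one may ask how such points move under a second element $b\in A$. Bergelson, Einsiedler and Tseng \cite{BET} introduced a method for this question, and Shi and Tseng \cite{ST} adapted it to noncompact spaces. One places an $a$-invariant measure of large entropy on nondense orbits, averages it along $b$, checks that mass survives, and uses measure rigidity to find $\mu_X$ in the limit. Kleinbock and Wu \cite{KW} have applied it on $\SL_3(\RR)/\SL_3(\ZZ)$.

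To run the method at small entropy, one has to classify the positive entropy measures for the rank two group generated by $a$ and $b$. This is the positive entropy case of the conjectures of Katok--Spatzier \cite{KS} and Margulis \cite{M}. For the full group $A$ and $\Gamma=\SL_n(\ZZ)$ it was solved by Einsiedler, Katok and Lindenstrauss \cite{EKL}, and maximal split tori in other groups are treated in \cite{EL15}. But two elements span $A$ only when $n\le3$. For smaller tori, the high entropy method \cite{EK} needs more than positivity of entropy. The closest result known to us is that of Einsiedler and Lindenstrauss \cite{EL23}, who handle non-maximal tori on irreducible arithmetic quotients of forms of $\SL_2$. Here we solve the problem in $\SL_n(\RR)$, for prime $n$, for the subgroups and lattices described next.

\subsection{Statement of results}
Throughout, $n$ is an odd prime. The \emph{rank} of a closed subgroup $T\subset A$ is the dimension of the real span of $\log T$. A measure $\mu$ has \emph{positive entropy} for $T$ if $h_\mu(t)>0$ for some $t\in T$. We call $T$ \emph{admissible} if, for every nonempty $I\subsetneq\{1,\dots,n\}$, the character
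\[
\chi_I\big(\mathrm{diag}(t_1,\dots,t_n)\big)=\prod_{i\in I}t_i
\]
is nontrivial on $T$. A generic subgroup of rank two is admissible.

\begin{thm}\label{thm1}
Let $\Gamma=\SL_n(\ZZ)$ and let $T\subset A$ be closed, admissible and of rank at least two. Then $\mu_X$ is the only $T$-invariant and ergodic probability measure on $X$ with positive entropy.
\end{thm}

\begin{thm}\label{thm2}
Let $\cO$ be an order in a central division algebra $D$ of degree $n$ over $\QQ$. Identify $D\otimes\RR$ with $\Mat_n(\RR)$ and put $\Gamma=\cO\cap G$, so that $X$ is compact. Then the conclusion of Theorem \ref{thm1} holds for every closed $T\subset A$ of rank at least two.
\end{thm}

We refer to these two settings as the \emph{split case} and the \emph{compact case}. The method of \cite{BET,ST} now works at any positive entropy.

\begin{thm}\label{thm3}
In either case, let $a,b\in A$ generate a group of rank two, assumed admissible in the split case. Let $\nu$ be an $a$-invariant and ergodic probability measure with $h_\nu(a)>0$. Suppose that a subsequence of
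\begin{equation}\label{eq:avg}
\frac1K\sum_{k=0}^{K-1}(b^k)_*\nu
\end{equation}
converges to a probability measure, as is automatic in the compact case. Then $\{b^kx:k\ge0\}$ is dense in $X$ for $\nu$-almost every $x$.
\end{thm}

\begin{coro}\label{cor}
Let $a,b$ be as in Theorem \ref{thm3}, and let $Y\subset X$ be a compact $a$-invariant set of positive topological entropy. In the compact case $Y$ contains points with dense $b$-orbit. In the split case it contains points with unbounded $b$-orbit.
\end{coro}

\begin{proof}
The variational principle gives an ergodic measure $\nu$ on $Y$ of positive entropy. If all points of $Y$ have bounded $b$-orbits, then \eqref{eq:avg} is tight, and by Theorem \ref{thm3} almost all of these orbits are dense. In the split case that is a contradiction.
\end{proof}

\begin{rema}
Admissibility is necessary in Theorem \ref{thm1}. If $\chi_I$ is trivial on $T$, then $T\subset\SL(\RR^I)\times\SL(\RR^{I^c})$. The orbit of $\ZZ^n$ under this group is closed, and its invariant probability measure has positive entropy for $T$. For $n=3$, Theorem \ref{thm1} is contained in \cite{EKL}. We prove nothing about composite $n$ or zero entropy.
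\end{rema}

\subsection{Ideas in the proof}
Positive entropy makes the measure recurrent along a unipotent group $V$. Higher rank supplies an element $a_0\in T$ commuting with $V$. As in the low entropy method \cite{L,EKL,EL08}, which goes back to Ratner, we move two nearby points of one $a_0$-ergodic component along $V$ until they separate. As in \cite{EL08,BQ}, we then compare leafwise measures in the direction of separation.

The difficulty is that the points may separate at a scale where the measure along $V$ is degenerate. We show that separation occurs at a set of scales of positive density, so that some scale is usable. This rests on a Diophantine property of typical points. The idea of combining integrality with quantitative recurrence along $V$ is due to \cite{EL23}. Our treatment of rational subspaces is in the spirit of linearization \cite{DM,LMMS} and of the nondivergence estimates for fractal measures in \cite{KLW}.

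\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec:main}

We treat both cases together, postponing Propositions \ref{prop:iso}, \ref{prop:sep} and \ref{prop:inv} to Sections \ref{sec:iso}, \ref{sec:sep} and \ref{sec:inv}. In the split case put $\cO=\Mat_n(\ZZ)$. For $x=g\Gamma$, the ring $\cO_x=g\cO g^{-1}$ contains the stabilizer of $x$, and its elements have integral characteristic polynomials. The word \emph{$x$-rational} refers to the rational structure that it defines. In the split case we also regard $x$ as the lattice $g\ZZ^n$. Vectors carry the Euclidean norm and matrices the operator norm.

Let $\mu$ be $T$-invariant and ergodic with positive entropy. We may assume that $T$ is connected. Indeed, $T$ is cocompact in its span $\overline T$, and $\int_{\overline T/T}t_*\mu\,dt$ is $\overline T$-ergodic with positive entropy. If this average is $\mu_X$, then so is $\mu$, because $\mu_X$ is $T$-ergodic.

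\begin{lem}\label{lem:rec}
Consider a finite-dimensional representation of $T$ that is diagonalizable over $\RR$. A measurable $T$-equivariant map from $X$ to the subspaces of this representation is almost everywhere equal to one $T$-invariant subspace.
\end{lem}

\begin{proof}
A recurrent point of an element of $T$ on a Grassmannian is fixed. Apply Poincar\'e recurrence and then ergodicity.
\end{proof}

We use the theory of leafwise measures from \cite[\S\S6--9]{EL10}. Let a closed subgroup $U$ act freely almost everywhere. The leafwise measure $\vartheta_x$ is a Radon measure on $U$, defined up to a scalar and with $1$ in its support. It describes the conditional measures of $\mu$ on bounded pieces of $Ux$. On a set of full measure,
\begin{equation}\label{eq:leaf}
\vartheta_{ux}\,u\propto\vartheta_x\quad(u\in U),\qquad \vartheta_{tx}\propto t\vartheta_xt^{-1},
\end{equation}
where the second relation holds for each $t\in T$ if $T$ normalizes $U$.

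For a nonzero root $\alpha$ of $T$, the \emph{coarse Lyapunov subgroup} is generated by the root groups whose roots on $T$ are positive multiples of $\alpha$. The entropy of $t$ is the sum of the contributions of the coarse Lyapunov subgroups that it expands, and a contribution vanishes if the leafwise measures are trivial \cite{EK,EL10}. So we can fix $\alpha$ whose subgroup $U$ has nontrivial $\vartheta_x$ almost everywhere. Fix also $a\in T$ expanding $U$, and $a_0\in T\setminus\{1\}$ in the kernel of $\alpha$.

Apply Lemma \ref{lem:rec} to the polynomials of each given degree that vanish on $\supp\vartheta_x$. It shows that the Zariski closure $V$ of $\supp\vartheta_x$ is almost surely constant and normalized by $T$. By \eqref{eq:leaf}, $Vv=V$ for $\vartheta_x$-almost every $v$, so $VV\subset V$. Hence $V$ is a nontrivial connected unipotent group, and $\vartheta_x$ is also the leafwise measure along $V$.

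Let $B_0\subset V$ be the exponential of the closed Hilbert--Schmidt unit ball of $\operatorname{Lie}V$, and put $B_\rho=a^\rho B_0a^{-\rho}$. These sets are symmetric and increase with $\rho$. Fix $\beta\in\NN$ with $B_0B_0\subset B_\beta$.

There is a monotone sequence of measurable partitions subordinate to $V$, indexed by $\rho\in\ZZ$ and shifted by $a$; see \cite[\S9]{MT} and \cite[\S7]{EL10}. Its atoms are $[x]_\rho=\Delta_\rho(x)x$, where
\[
\Delta_\rho(x)=a^\rho\Delta_0(a^{-\rho}x)a^{-\rho}
\]
is a bounded neighbourhood of $1$ in $V$ that increases with $\rho$. Almost surely these neighbourhoods exhaust $V$ as $\rho\to\infty$ and shrink to $1$ as $\rho\to-\infty$. The conditional measure $\mu_{x,\rho}$ on $[x]_\rho$ is the normalized image of $\vartheta_x|_{\Delta_\rho(x)}$.

Let $\cP$ be the space of functions on $V$ given by polynomials of degree at most $n$ in the matrix entries. A \emph{polynomial map} will mean a vector-valued map with coordinates in $\cP$, such as $v\mapsto vYv^{-1}$, or $v\mapsto v\omega$ with $\omega\in\bigwedge^k\RR^n$. Write $|p|_\rho=\sup_{B_\rho}\|p\|$. Decomposing $p$ into eigenfunctions for conjugation by $a$ gives constants $\lambda,\lambda'>0$ such that
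\begin{equation}\label{eq:growth}
e^{\lambda s}\,|p-p(1)|_\rho\ll|p|_{\rho+s}\ll e^{\lambda's}|p|_\rho\qquad(s\ge0).
\end{equation}
By compactness at $\rho=0$ and rescaling,
\begin{equation}\label{eq:prod}
|p|_\rho\,|q|_\rho\ll\sup_{v\in B_\rho}\|p(v)\|\,\|q(v)\|.
\end{equation}

The dimension of the space of $p\in\cP$ vanishing $\vartheta_x$-almost everywhere on $B_\rho$ has a distribution independent of $\rho$. It also tends to zero as $\rho\to\infty$, so it is zero. By compactness of the unit sphere of $\cP$, for almost every $x$ there is $\eta>0$ with
\begin{equation}\label{eq:nonconc}
\vartheta_x\{v\in B_0:\|p(v)\|>\eta|p|_0\}\ge\eta\,\vartheta_x(B_0)\qquad\text{for all }p\ne0.
\end{equation}
For vector-valued $p$, compose with a norming functional. The same argument applies with $\Delta_0(x)$ in place of $B_0$.

For a matrix $Y$ put $\|Y\|_\rho=\sup_{v\in B_\rho}\|vYv^{-1}\|$. This is a submultiplicative norm.

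\begin{prop}\label{prop:iso}
For every $\xi>0$ there is $L$ such that the following holds for $x$ outside a set of measure $\xi$. For all sufficiently large $m$, every $\gamma\in\cO_x$ with $\|\gamma\|_{Lm}\le e^m$ is scalar.
\end{prop}

Let $C$ be the centralizer of $V$ in $G$. Since $n$ is odd, the only scalar in $G$ is $1$. Proposition \ref{prop:iso} therefore shows that $C$ acts freely at almost every point.

Let $M_x=\lim_K\frac1K\sum_{k<K}\delta_{a_0^kx}$ be the $a_0$-ergodic component of $\mu$ at $x$. Since $a_0$ commutes with $V$ and $T$,
\begin{equation}\label{eq:equiv}
M_{gx}=g_*M_x\quad(g\in V\cup T),\qquad \vartheta_{x'}=\vartheta_x\quad\text{for $M_x$-almost every }x',
\end{equation}
where we normalize $\vartheta_x(B_0)=1$. Put $\cD_R(x)=\{gx:g\in G,\ \|g-1\|_R\le1/8\}$.

\begin{prop}\label{prop:sep}
There are $c>0$ and a set of measure greater than $3/4$ whose points satisfy $M_x(\cD_R(x))\le e^{-cR}$ for all sufficiently large $R$.
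\end{prop}

\begin{prop}\label{prop:inv}
The measure $\mu$ is invariant under a nontrivial connected unipotent subgroup normalized by $T$.
\end{prop}

\subsection{Finishing the proof of Theorems \ref{thm1} and \ref{thm2}}
By Proposition \ref{prop:inv}, $\mu$ is invariant under a one-parameter unipotent group $U_1$ normalized by $T$. By Ratner's theorem \cite{R}, each orbit $U_1x$ equidistributes in a homogeneous set $H_xx$ with $H_x$ connected. Moreover, $H_x$ is the identity component of the smallest $x$-rational algebraic group containing $U_1$ \cite[Proposition 3.2]{Sh}. By Lemma \ref{lem:rec}, $H_x$ is almost surely a fixed group $H$ normalized by $T$, and $\mu$ is $H$-invariant. It remains to show that $H=G$.

In the split case, let $k$ be the least dimension of a nonzero $H$-invariant $x$-rational subspace, and let $W$ be the sum of all those of dimension $k$. By Lemma \ref{lem:rec}, $W$ is constant and $T$-invariant. Under $x\mapsto tx$, the covolume of $W\cap x$ is multiplied by $\chi_I(t)$ for some fixed $I$ with $|I|=\dim W$. Poincar\'e recurrence and admissibility force $W=\RR^n$. As $W$ is a direct sum of spaces of dimension $k$, we get $k\mid n$. If $k=1$, then $U_1$ would act trivially, so $k=n$. Thus $H$ is irreducible over $\QQ$.

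In both cases the unipotent radical of $H$ is therefore trivial: in the split case its fixed space is rational and invariant, and in the compact case $D$ has no nonzero nilpotent elements. Also, the commutant of $H$ in $\cO_x\otimes\QQ$ is a division algebra. A nonscalar element of it would generate a field of degree $n$. It would then have distinct eigenvalues, and could not commute with $U_1$. So the commutant is scalar, and $H$ is semisimple and absolutely irreducible.

By a theorem of Gabber \cite[Theorem 1.6]{Ka}, an irreducible semisimple subalgebra of $\mathfrak{sl}_n(\mathbb C)$, for $n$ prime, is $\mathfrak{sl}_n$, $\mathfrak{so}_n$, the symmetric power of $\mathfrak{sl}_2$, or $\mathfrak g_2$ with $n=7$. If $H\ne G$, then $H$ preserves a nondegenerate symmetric bilinear form, unique up to a scalar.

In the split case $T$ preserves this form as well, since it normalizes $H$ and has determinant one. The $n$ diagonal characters of $T$ are then permuted by inversion. As $n$ is odd, one of them is trivial, contrary to admissibility. In the compact case, uniqueness shows that the adjoint involution of the form is defined over $\QQ$. Hence $D\cong D^{\mathrm{op}}$, whereas the Brauer class of $D$ has odd order $n$. So $H=G$ and $\mu=\mu_X$. \qed

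\section{Proof of Theorem \ref{thm3}}

We first check that positive entropy survives in the limit.

\begin{lem}\label{lem:usc}
Let $\nu_k$ be $a$-invariant probability measures converging to a probability measure $\mu$. If $\inf_k h_{\nu_k}(a)>0$, then $h_\mu(a)>0$.
\end{lem}

\begin{proof}
Write $\nu'=\nu_k$. Define $B_\rho$, $\beta$, $\vartheta_x$ and $\nu'_{x,R}$ as in Section \ref{sec:main}, now for $\nu'$ and the whole horospherical group expanded by $a$. Put
\[
q(x)=\frac{\vartheta_x(B_1\setminus B_0)}{\vartheta_x(B_{1+\beta})},\qquad \Theta(x)=\frac{\vartheta_x(B_{1+\beta})}{\vartheta_x(B_0)}.
\]
The entropy is the mean exponential growth rate of $\vartheta_x(B_\rho)$ \cite[Theorem 7.6]{EL10}. By the ergodic theorem and the inequality $\log(1+t)\le\sqrt t$,
\[
h_{\nu'}(a)=\int\log(1+q\Theta)\,d\nu'\le\Big(\int q\,d\nu'\int\Theta\,d\nu'\Big)^{1/2}.
\]

The measure $d\nu'_{x,R}(y)\,d\nu'(x)$ is symmetric in $x$ and $y$. Integrate the kernel $\mathbf 1_{B_{1+\beta}x}(y)/\nu'_{x,R}(B_0x)$ against it. The integral in $x$ is at most the number of right translates of $B_{-\beta}$ needed to cover $B_{1+\beta}$. The integral in $y$ tends to $\Theta(x)$ as $R\to\infty$. So $\int\Theta\,d\nu'\ll1$, and $\int q\,d\nu'$ is bounded below independently of $k$.

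The kernel $\mathbf 1_{(B_1\setminus B_0)x}(y)/\nu'_{x,R}(B_{1+\beta}x)$ defines a measure on $X\times X$ with both marginals at most $\nu'$. For large $R$ its mass is at least $\frac12\int q\,d\nu'$. Letting $k\to\infty$ along a subsequence, we obtain a nonzero measure with marginals at most $\mu$, carried by pairs $(x,ux)$ with $u\ne1$ in the horospherical group. If $h_\mu(a)=0$, then the leafwise measures of $\mu$ are trivial, and by \eqref{eq:leaf} a set of full measure contains no such pair. Hence $h_\mu(a)>0$.
\end{proof}

Let $\mu$ be a probability limit of \eqref{eq:avg}. It is invariant under $a$ and $b$, and $h_\mu(a)>0$ by Lemma \ref{lem:usc}. Theorems \ref{thm1} and \ref{thm2}, applied to its ergodic components, give $\mu\ge c\mu_X$ for some $c>0$.

We conclude as in \cite{BET,ST}. The set of points with nondense forward $b$-orbit is $a$-invariant, so its $\nu$-measure is $0$ or $1$. Suppose it is $1$. Using a countable base $(O_j)$ of nonempty open sets, write $\nu=\sum_j\nu^{(j)}$, where $\nu^{(j)}$ is carried by points whose orbits miss $O_j$. Along a further subsequence, the averages of each $\nu^{(j)}$ converge to a $b$-invariant measure $\mu^{(j)}$, and $\mu=\sum_j\mu^{(j)}$. Since $\mu^{(j)}(O_j)=0$ and $\mu_X$ is $b$-ergodic, each $\mu^{(j)}$ is singular to $\mu_X$. This contradicts $\mu\ge c\mu_X$. \qed

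\section{Proof of Proposition \ref{prop:iso}}\label{sec:iso}

We return to the notation of Section \ref{sec:main}. Say that a set $E\subset X$ is \emph{$\eta$-thin at $(y,\rho)$} if there is a polynomial map $p\neq0$ with
\[
\|p(v)\|\le\eta|p|_\rho\qquad\text{whenever }v\in B_\rho\text{ and }vy\in E.
\]

\begin{lem}\label{lem:thin}
Given $\xi>0$, there are $\eta,c>0$, a set $X_\xi$ of measure greater than $1-\xi$, and sets $\cG(\epsilon,R)$, for $\epsilon>0$ and $R\in\NN$, with the following properties.
\begin{enumerate}
\item For each $\epsilon$, every point of $X_\xi$ lies in $\cG(\epsilon,R)$ for all large $R$.
\item Let $R$ be large in terms of $\epsilon$ and $\xi$, and let $J\subset[0,R]$ be an interval of length at least $\epsilon R$. For almost every $x$, every Borel set $E\subset[x]_R\cap\cG(\epsilon,R)$ that is $\eta$-thin at $(y,\rho)$ for all $y\in E$ and $\rho\in J$ satisfies $\mu_{x,R}(E)\le e^{-c\epsilon R}$.
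\end{enumerate}
\end{lem}

\begin{proof}
We use \eqref{eq:nonconc} for $\Delta_0$ and the fact that the atoms shrink to points. Choosing $j\in\NN$, then $\eta$, then $\ell\in\NN$, we find a set $Y$ of measure greater than $1-\xi/2$ whose points $y$ have two properties. First, $\Delta_0(y)\subset B_j$. Second, for every $p\ne0$, the atoms $[z]_{-\ell}$ contained in
\[
\{vy:v\in\Delta_0(y),\ \|p(v)\|>\eta|p|_j\}
\]
have total $\mu_{y,0}$-measure at least $\eta$.

Call an integer $\rho$ \emph{good for $y$} if $a^{-\rho}y\in Y$. Let $X_\xi$ be the set of points whose good integers have density greater than $1/2$. Let $\cG(\epsilon,R)$ be the set of points for which each subinterval of $[0,R]$ of length $\epsilon R/2$ contains at least $\epsilon R/8$ good integers. The ergodic theorem gives $\mu(X_\xi)>1-\xi$, and (1) follows.

For (2), each $y\in E$ has at least $\epsilon R/(8\ell)$ good integers $\rho\ge0$ with $\rho+j\in J$ in a single residue class modulo $\ell$. Split $E$ into $\ell$ parts accordingly and consider one part, still called $E$. Put $E_\rho=\{z:\mu_{z,\rho}(E)>0\}$ and $q_\rho(z)=\mu_{z,\rho}(E_{\rho-\ell})$. If $y\in E$ and $\rho$ is one of these good integers, then thinness at $(y,\rho+j)$ gives $q_\rho(y)\le1-\eta$.

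Consider the product $\prod_\rho\mathbf 1_{E_{\rho-\ell}}/q_\rho$ over all $\rho\in[0,R]$ in the residue class, with $0/0=0$. Taking conditional expectations from the smallest $\rho$ upward shows that its $\mu_{x,R}$-integral is at most $1$. Almost everywhere on $E$ it is at least $(1-\eta)^{-\epsilon R/(8\ell)}$. Summing over the $\ell$ parts proves (2).
\end{proof}

The next lemma concerns only the split case. For an $x$-rational subspace $W$, let $\omega_W$ be the wedge product of a basis of $W\cap x$, and put
\[
H_\rho(W)=\log\sup_{v\in B_\rho}\|v\omega_W\|.
\]
Let $\cW_x(m,\rho)$ be the family of $x$-rational $W$ with $0<\dim W<n$ and $H_\rho(W)\le m$.

\begin{lem}\label{lem:dioph}
For every $\xi>0$ there is $L$ such that, for $x$ outside a set of measure $\xi$, the family $\cW_x(m,Lm)$ is empty for all large $m$.
\end{lem}

\begin{proof}
Throughout, $m$ is large. Let $X(m)$ be the set of $x$ with $\|\omega_W\|\ge e^{-m}$ for all $x$-rational $W$. These sets increase to $X$.

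\smallskip
\emph{Step 1: a canonical subspace.}
If $\cW_x(m,\rho)$ is nonempty, let $k$ be the least dimension of its members, and let $W_x(m,\rho)$ be the sum of its members of dimension $k$. Define the \emph{type}
\[
\tau_x(m,\rho)=(n-k)n+\dim W_x(m,\rho)\in[1,n^2],
\]
and give the empty family type $0$. Enlarging a family does not lower its type, and if the type is unchanged then so are $k$ and the sum. In particular $\tau_x$ is nondecreasing in $m$ and nonincreasing in $\rho$.

For $K\ge3n$, call $x$ \emph{$(m,\rho,K)$-stable} if $x\in X(m)$ and $\tau_x(m,\rho)=\tau_x(Km,\rho)>0$. We claim that there is a constant $L_0$ such that
\begin{equation}\label{eq:canon}
W_x(m,\rho)\in\cW_x(3nm,\rho)\qquad\text{if $x$ is $(m,\rho,K)$-stable and }\rho\ge L_0m.
\end{equation}
Covolumes satisfy $\|\omega_{W\cap W'}\|\|\omega_{W+W'}\|\le\|\omega_W\|\|\omega_{W'}\|$ \cite[Lemma 5.6]{EMM}. Apply this in each lattice $vx$ and use \eqref{eq:prod}. For $x\in X(m)$ it follows that
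\[
\max\{H_\rho(W\cap W'),H_\rho(W+W')\}\le H_\rho(W)+H_\rho(W')+2m.
\]
Build $W_x(m,\rho)$ by adding members of dimension $k$ one at a time, each not contained in the previous sum. All the sums and intersections that occur have $H_\rho\le3nm$. The intersections have dimension less than $k$, so they are zero by stability. Thus $k$ divides $\dim W_x(m,\rho)$.

If $W_x(m,\rho)=\RR^n$, then $k=1$, because $n$ is prime. In that case $x$ has $n$ independent vectors $w_i$ with $\|vw_i\|\le e^m$ on $B_\rho$. Their determinant is at least $1$ in absolute value, so $\|v\|\ll e^{nm}$ on $B_\rho$. For large $L_0$ this contradicts \eqref{eq:growth}, and \eqref{eq:canon} follows.

Next, suppose that $x$ and $gx$ are both $(m,\rho,K)$-stable and that $|H_\rho(gW)-H_\rho(W)|\le(K-1)m$ for all $W$. Then $g\cW_x(m,\rho)\subset\cW_{gx}(Km,\rho)$, and symmetrically. So the types agree and
\begin{equation}\label{eq:comp}
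W_{gx}(m,\rho)=gW_x(m,\rho).
\end{equation}
By \eqref{eq:growth}, we have $|H_\rho(gW)-H_\rho(W)|\ll s+1$ if $g\in B_{\rho+s}$ with $s\ge0$, or if $g\in T$ and $\|\log g\|\le s$.

\smallskip
\emph{Step 2: the family is usually empty.}
By admissibility there is a one-parameter group $(t_s)\subset T$ on which every $\chi_I$ is nontrivial. For $\omega\ne0$ in $\bigwedge^k\RR^n$, with $0<k<n$, the function $s\mapsto\log\|t_s\omega\|$ is within $O(1)$ of a maximum of affine functions with fixed nonzero slopes. So it lies in $[-m,3nm]$ for only $O(m)$ integers $s$.

Let $\rho\ge L_0m$. By \eqref{eq:canon} and \eqref{eq:comp}, for a small constant $c_1$, at most $O(m)$ of the points $t_sx$ with $s\in\ZZ\cap[0,c_1K'm]$ are $(m,\rho,K')$-stable. Hence the set of $(m,\rho,K')$-stable points has measure $O(1/K')$.

If $x\in X(m)$ and $\cW_x(m,Lm)\ne\emptyset$, then by pigeonholing types, $x$ is $(K'^im,Lm,K')$-stable for some $0\le i<n^2$. Taking $K'$ large, we conclude that for every sufficiently large $L$,
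\begin{equation}\label{eq:often}
\limsup_{m\to\infty}\mu\{x:\cW_x(m,Lm)\ne\emptyset\}<\xi/2.
\end{equation}

\smallskip
\emph{Step 3: critical points.}
Fix an integer $C_1\ge6n/\lambda$. Fix an integer $K\ge3n$ so large that \eqref{eq:comp} applies to every $g\in B_{\rho+2C_1m}$. Call $x$ \emph{$(m,\rho)$-critical} if it is $(m,\rho,K)$-stable and $W=W_x(m,\rho)$ satisfies
\[
\sup_{v\in B_{\rho+1}}\|v\omega_W-\omega_W\|\ge1.
\]
Define $K_\tau=6nK\prod_{\sigma<\tau}K_\sigma$ for $1\le\tau\le n^2$, and $K_*=\prod_\tau K_\tau$. Fix an integer $L\ge L_0K_*$ for which \eqref{eq:often} holds. Suppose that $m_0$ is a large integer, $x\in X(m_0)$, and
\begin{equation}\label{eq:trans}
\cW_x(m_0,Lm_0)\ne\emptyset,\qquad\cW_x(K_*m_0,LK_*m_0)=\emptyset.
\end{equation}
We claim that $x$ is $(m,\rho)$-critical for some integers $m\in[m_0,K_*m_0]$ and $\rho\in[Lm_0,LK_*m_0]$.

Consider the pairs of integers $m\ge m_0$, $\rho\ge Lm_0$ for which
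\[
\tau:=\tau_x(m,\rho)=\tau_x(K_\tau m,\rho)>0\qquad\text{and}\qquad K_\tau m\le K_*m_0 .
\]
Such a pair exists: start from $(m_0,Lm_0)$, and replace $m$ by $K_\tau m$, with $\tau$ the current type, for as long as this raises the type. Choose a pair with $\tau$ minimal, and put $W=W_x(m,\rho)$. By \eqref{eq:canon}, $H_\rho(W)\le3nm$. Let $\rho'\ge\rho$ be the largest integer with $H_{\rho'}(W)\le6nm$. By \eqref{eq:trans}, $\rho'<LK_*m_0$.

Run the same procedure from $(6nm,\rho')$. The types met there are positive, and they are at most $\tau$ as long as the first parameter is at most $K_\tau m$. By minimality, the procedure cannot stop at a type less than $\tau$. So it reaches type $\tau$ at some $m'\le K_\tau m/K$. Then $x$ is $(m',\rho',K)$-stable and $W_x(m',\rho')=W$. Since $H_{\rho'+1}(W)>6nm$ and $\|\omega_W\|\le e^{3nm}$, the point $x$ is $(m',\rho')$-critical. This proves the claim.

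\smallskip
\emph{Step 4: critical points are rare.}
Let $E$ be the set of $(m,\rho)$-critical points, with $m,\rho$ in the ranges of the claim. Take $y\in E$, put $p(v)=v\omega_{W_y(m,\rho)}$, and let $s\in[C_1m,2C_1m]$. By \eqref{eq:growth}, $|p|_{\rho+s}\gg e^{6nm}$. If $v\in B_{\rho+s}$ and $vy\in E$, then \eqref{eq:comp} and \eqref{eq:canon} give $\|p(v)\|\le e^{3nm}$. So for any fixed $\eta$ and large $m_0$, the set $E$ is $\eta$-thin at $(y,\rho+s)$.

Apply Lemma \ref{lem:thin} with $\xi/2$, with $R=(L+2C_1)K_*m_0$, and with $\epsilon=C_1m_0/R$, which does not depend on $m_0$. It gives $\mu(E\cap\cG(\epsilon,R))\le e^{-cC_1m_0}$. There are $O(m_0^2)$ pairs $(m,\rho)$. By the Borel--Cantelli lemma, almost every $x\in X_{\xi/2}$ satisfies \eqref{eq:trans} for only finitely many $m_0=K_*^i$.

By \eqref{eq:often} and Fatou's lemma, outside a set of measure $\xi/2$ the family $\cW_x(K_*^i,LK_*^i)$ is empty for infinitely many $i$. Therefore, outside a set of measure $\xi$, it is empty for all large $i$. By monotonicity the lemma holds with $LK_*$ in place of $L$.
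\end{proof}

We now prove Proposition \ref{prop:iso}. Let $\gamma\in\cO_x$ satisfy $\|\gamma\|_{Lm}\le e^m$. The implied constants below do not depend on $L$.

Suppose first that $\gamma$ has distinct eigenvalues. They are at most $e^m$ in absolute value, and the discriminant is a nonzero integer, so they are $e^{-O(m)}$-separated. By Lagrange interpolation, the eigenprojections $P_i=w_i\otimes f_i$ satisfy $\|P_i\|_{Lm}\le e^{O(m)}$. Normalize $\|w_i\|=1$, so that $1\le\|f_i\|\le e^{O(m)}$. Since $vP_iv^{-1}=vw_i\otimes f_iv^{-1}$, inequality \eqref{eq:prod} gives $\|vw_i\|\le e^{O(m)}$ on $B_{Lm}$. Hence $v=\sum_ivw_i\otimes f_i$ has norm at most $e^{O(m)}$ on $B_{Lm}$. For large $L$ this contradicts \eqref{eq:growth}.

So $\gamma$ has a repeated eigenvalue. If $\QQ[\gamma]$ is a field, then its degree divides $n$ and is less than $n$, so $\gamma$ is scalar. This settles the compact case.

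In the split case, suppose that $\QQ[\gamma]$ is not a field. Let $f$ be a monic irreducible factor of the characteristic polynomial of $\gamma$. Then $\zeta=f(\gamma)\in\cO_x$ is singular and nonzero, and $\|\zeta\|_{Lm}\le e^{O(m)}$. Let $W$ be its image and $k=\dim W$. We have $\bigwedge^k\zeta=\omega_W\otimes\varphi$, where $\varphi$ is a nonzero vector of the lattice dual to $\bigwedge^kx$. Thus $\|\varphi\|$ is bounded below in terms of $x$, and \eqref{eq:prod} gives $H_{Lm}(W)\ll m$ once $m$ is large in terms of $x$. For large $L$, Lemma \ref{lem:dioph} excludes this outside a set of measure $\xi$. \qed

\section{Proof of Proposition \ref{prop:sep}}\label{sec:sep}

Say that $g\in G$ has \emph{class} $R\in\NN$ if $\|g-1\|\le1/4$ and
\[
\sup_{v\in B_R}\|vgv^{-1}-g\|\le\tfrac14<\sup_{v\in B_{R+1}}\|vgv^{-1}-g\|.
\]
Then $\|g\|_R\le2$ and $\|g^{-1}\|_R\le2$. Put $F_R(x)=\{gx:g\text{ has class }R\}$, so that
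\begin{equation}\label{eq:cover}
\cD_R(x)\subset Cx\cup\bigcup_{R'\ge R}F_{R'}(x).
\end{equation}

Almost surely $M_x(Cx)=0$. Indeed, $C$ acts freely at $x$, so the restriction of $M_x$ to $Cx$ lifts to a finite measure on $C$. The lift is invariant under left translation by $a_0\in C$, and $a_0^k\to\infty$, so it is zero.

By Proposition \ref{prop:iso}, there are $L$, $m_1$ and a set $X'$ of measure greater than $7/8$ on which its conclusion holds for all $m\ge m_1$. Put $\epsilon=\min\{1/2,1/(4\lambda'L)\}$, and take the sets of Lemma \ref{lem:thin} for $\xi=1/8$. Write $X'_R=X'\cap\cG(\epsilon/2,2R)$. For $x,x'\in X$ and large $R$, consider
\[
E=\{vx\in[x]_{2R}\cap X'_R:\ v\in V,\ vx'\in F_R(vx)\}.
\]

We check that $E$ is thin. Let $y=vx\in E$, and write $vx'=gy$ with $g$ of class $R$. Put $p(w)=wgw^{-1}$, and let $s\in[\epsilon R,2\epsilon R]$. By \eqref{eq:growth}, $|p|_{R+s}\gg e^{\lambda\epsilon R}$. Suppose that $w\in B_{R+s}$ and $wy\in E$. Then $wgy=g_1wy$ for some $g_1$ of class $R$. The element $\gamma=g^{-1}w^{-1}g_1w$ fixes $y$, and for large $R$,
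\[
\|\gamma\|_R\le2\|g_1\|_{R+s+\beta}\le e^{R/L}.
\]
Since $y\in X'$, we get $\gamma=1$. So $p(w)=g_1$ has norm at most $2$, and $E$ is $\eta$-thin at $(y,R+s)$.

Lemma \ref{lem:thin} gives $\mu_{x,2R}(E)\le e^{-c\epsilon R}$ for almost every $x$ and every $x'$. Integrate this against $dM_x(x')\,d\mu(x)$. Since $M_{vx}=v_*M_x$, the result is
\[
\int_{X'_R}M_y(F_R(y))\,d\mu(y)\le e^{-c\epsilon R}.
\]
By the Borel--Cantelli lemma, almost every $y\in X'\cap X_{1/8}$ satisfies $M_y(F_R(y))\le e^{-c\epsilon R/2}$ for all large $R$. Now sum in \eqref{eq:cover}. \qed

\section{Proof of Proposition \ref{prop:inv}}\label{sec:inv}

Let $\mathfrak c\subset\Mat_n(\RR)$ be the algebra of matrices commuting with $V$, and put
\[
\mathfrak n=\{Y\in\mathfrak c:\tr(YZ)=0\text{ for all }Z\in\mathfrak c\}.
\]
This is an ideal of $\mathfrak c$. Its elements satisfy $\tr Y^k=0$ for all $k\ge1$, so they are nilpotent. Hence $N=1+\mathfrak n$ is a connected unipotent subgroup of $C$, normalized by $T$.

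Let $\tilde\mu$ be the image of $\mu$ under $x\mapsto(M_x,x)$, and let $N$ act on the second coordinate only. Let $S_x$ be the leafwise measure of $\tilde\mu$ along $N$ at $(M_x,x)$, normalized on a fixed ball. It is the leafwise measure of $M_x$ at $x$. On a set of full measure,
\begin{equation}\label{eq:Sleaf}
S_{ux}\,u\propto S_x\qquad\text{if }u\in N\text{ and }M_{ux}=M_x.
\end{equation}

Each $v\in V$ commutes with $N$. So the leafwise measure of $v_*M$ at $vx'$ equals that of $M$ at $x'$, for $M$-almost every $x'$. By \eqref{eq:equiv}, the measure $\vartheta_x$ depends only on $M_x$, and Fubini's theorem gives
\begin{equation}\label{eq:Sinv}
S_{vx}=S_x\qquad\text{for almost every $x$ and $\vartheta_x$-almost every }v.
\end{equation}

Let $\Sigma_x$ be the closed subgroup of all $u\in N$ with $S_xu\propto S_x$. Since $S_x$ is $T$-equivariant, Lemma \ref{lem:rec} shows that the identity component of $\Sigma_x$ is almost surely a fixed group $N'$ normalized by $T$.

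The measure $\mu$ is $N'$-invariant. To see this, note that the proportionality constants form a positive character of $N'$. Leafwise measures of a probability measure along a nilpotent group grow at most polynomially \cite[Theorem 6.30]{EL10}, so this character is trivial. By \eqref{eq:Sleaf}, $uN'u^{-1}=N'$ for $S_x$-almost every $u$. Thus $S_x$ is right $N'$-invariant and carried by the normalizer of $N'$, and so it is also left $N'$-invariant. It follows that $\tilde\mu$, and hence $\mu$, is $N'$-invariant \cite[\S6]{EL10}.

It remains to prove that $N'\ne\{1\}$. We need to know at how many scales the points of a set can separate. For $\Omega\subset G$ and $r>0$, let $\cN(\Omega,r)$ be the set of integers $\rho\ge0$ such that some $g\in\Omega\Omega^{-1}$ satisfies
\begin{equation}\label{eq:scale}
\|g-1\|_\rho\le r<\|g-1\|_{\rho+1}.
\end{equation}
Call $\sup_{g\in\Omega\Omega^{-1}}\|g-1\|_\rho$ the \emph{$\rho$-width} of $\Omega$.

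\begin{lem}\label{lem:count}
There are $C_0>1$ and $0<r_0\le1/8$ with the following property. If $r\le r_0$ and $\Omega$ has $0$-width at most $r$, then for every $R\in\NN$, the set $\Omega$ is a union of at most $C_0^{|\cN(\Omega,r)\cap[0,R)|}$ sets of $R$-width at most $r$.
\end{lem}

\begin{proof}
Let $\Omega'\subset\Omega$ have $\rho$-width at most $r$. If $\rho\notin\cN(\Omega,r)$, then it also has $(\rho+1)$-width at most $r$. Otherwise fix $g_0\in\Omega'$. By \eqref{eq:growth}, $\Omega'g_0^{-1}$ lies in a $\|\cdot\|_{\rho+1}$-ball about $1$ of radius $O(r)$, and this radius is at most $1/2$ if $r_0$ is small. Volume comparison in $\Mat_n(\RR)$ splits the ball into a bounded number $C_0$ of sets of $\|\cdot\|_{\rho+1}$-diameter at most $r/2$. If $g,g'$ lie in one of these sets, then
\[
\|gg'^{-1}-1\|_{\rho+1}\le\|g-g'\|_{\rho+1}\|g'^{-1}\|_{\rho+1}\le r.
\]
The lemma follows by induction on $R$.
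\end{proof}

Suppose now that $N'=\{1\}$, so that $\Sigma_x$ is almost surely discrete. We choose the constants in the following order.

\smallskip
\emph{Regular scales.}
Put $\delta_0=c/\log C_0$, with $c$ from Proposition \ref{prop:sep}. Call an integer $\rho\ge0$ \emph{regular for $x$} if $\vartheta_x(B_{\rho+\beta})\le\eta^{-1}\vartheta_x(B_\rho)$ and
\[
\vartheta_x\{v\in B_\rho:\|p(v)\|>\eta|p|_\rho\}\ge\eta\,\vartheta_x(B_\rho)\qquad\text{for all }p\ne0.
\]
This depends only on $\vartheta_x$, and it holds exactly when $0$ is regular for $a^{-\rho}x$. By \eqref{eq:nonconc}, we can fix $\eta$ so that $0$ is regular on a set of measure greater than $1-\delta_0/10$. By the ergodic theorem, on a set of measure greater than $4/5$ the irregular scales have density less than $\delta_0/2$.

\smallskip
\emph{A compact set of continuity.}
Choose $r\le r_0$ and a compact set $\cL$ with $\mu(X\setminus\cL)<\eta^2/100$, so that the following hold on $\cL$. The maps $x\mapsto M_x$ and $x\mapsto S_x$ are continuous, \eqref{eq:Sleaf} is valid, and $\Sigma_x$ contains no $u$ with $0<\|u-1\|\le r$.

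We claim that there is a set $\cL'\subset\cL$ of measure greater than $9/10$ whose points satisfy \eqref{eq:Sinv} and
\begin{equation}\label{eq:max}
\vartheta_x\{v\in B_\rho:vx\notin\cL\}\le\tfrac\eta3\,\vartheta_x(B_\rho)\qquad\text{for every regular }\rho.
\end{equation}
Fix $\rho_1$. In an atom $[x]_R$, consider the points $y$ with $B_{\rho_1+\beta}y\subset[x]_R$ at which \eqref{eq:max} fails for some regular $\rho\le\rho_1$. From the corresponding sets $B_\rho y$, select a maximal disjoint family, taking the largest scales first. The enlarged sets $B_{\rho+\beta}y$ of this family cover all the points considered. By regularity, those points have $\mu_{x,R}$-measure at most $3\eta^{-2}\mu_{x,R}(X\setminus\cL)$. Integrating, and letting $R\to\infty$ and then $\rho_1\to\infty$, proves the claim.

\smallskip
\emph{Choosing pairs.}
Intersect $\cL'$ with the set of Proposition \ref{prop:sep} and with the set where irregular scales have density less than $\delta_0/2$. The intersection has positive measure. By \eqref{eq:equiv}, there are an ergodic component $M$, a number $R_0$, and a subset $F$ of the intersection with $M(F)>0$, such that all $x\in F$ have $M_x=M$, have the same $\vartheta_x=\vartheta$, and satisfy $M(\cD_R(x))\le e^{-cR}$ for $R\ge R_0$.

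Let $0<\delta<r$. Choose a subset $\Omega x_0\subset F$ of positive $M$-measure, where $\Omega\subset G$ has $0$-width at most $\delta$. Each nonempty piece supplied by Lemma \ref{lem:count} is mapped by $g\mapsto gx_0$ into $\cD_R(x)$ for some $x\in F$. Therefore
\[
M(\Omega x_0)\le C_0^{|\cN(\Omega,r)\cap[0,R)|}e^{-cR}\qquad(R\ge R_0),
\]
and $\cN(\Omega,r)$ has lower density at least $\delta_0$. So it contains a regular scale $\rho\ge1/\delta$. We obtain points $x$ and $x'=gx$ of $F$ such that $\|g-1\|\le\delta$ and \eqref{eq:scale} holds.

\smallskip
\emph{Passing to the limit.}
By \eqref{eq:scale} and \eqref{eq:growth}, the map $p(v)=vgv^{-1}-1$ satisfies $r\ll|p|_\rho\le r$. Use regularity of $\rho$, together with \eqref{eq:max} and \eqref{eq:Sinv} at both $x$ and $x'$. They give $v\in B_\rho$ such that, with $\tilde g=vgv^{-1}$,
\[
vx,vx'\in\cL,\qquad S_{vx}=S_x,\qquad S_{vx'}=S_{x'},\qquad \eta r\ll\|\tilde g-1\|\le r.
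\]
Also $vx'=\tilde g\,vx$, and $M_{vx}=v_*M=M_{vx'}$.

Let $\delta\to0$ along a sequence such that $x$ and $x'$ converge, necessarily to the same point of $\cL$, and such that $vx\to y$ and $\tilde g\to u$. By continuity on $\cL$,
\[
y,uy\in\cL,\qquad M_{uy}=M_y,\qquad S_{uy}=S_y,\qquad0<\|u-1\|\le r.
\]

Finally, $u\in N$. The polynomial map $q(w)=w\tilde gw^{-1}-\tilde g$ vanishes at $1$, and $|q|_\rho\ll1$ because $B_\rho v\subset B_{\rho+\beta}$. So $|q|_0\ll e^{-\lambda\rho}\to0$ by \eqref{eq:growth}, and $u$ commutes with $V$. For $Z\in\mathfrak c$ we have $\tr((\tilde g-1)Z)=\tr((g-1)Z)\to0$. Thus $u-1\in\mathfrak n$.

Now \eqref{eq:Sleaf} gives $S_yu\propto S_y$, that is, $u\in\Sigma_y$. This contradicts the choice of $\cL$ and $r$. Hence $N'\ne\{1\}$. \qed

\begin{thebibliography}{99}

\bibitem{BQ} Y. Benoist and J.-F. Quint, \emph{Mesures stationnaires et ferm\'es invariants des espaces homog\`enes}, Ann. of Math. 174 (2011), 1111--1162.

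\bibitem{BET} V. Bergelson, M. Einsiedler and J. Tseng, \emph{Simultaneous dense and nondense orbits for commuting maps}, Israel J. Math. 210 (2015), 23--45.

\bibitem{DM} S. G. Dani and G. A. Margulis, \emph{Limit distributions of orbits of unipotent flows and values of quadratic forms}, Adv. Soviet Math. 16 (1993), 91--137.

\bibitem{EK} M. Einsiedler and A. Katok, \emph{Rigidity of measures: the high entropy case and non-commuting foliations}, Israel J. Math. 148 (2005), 169--238.

\bibitem{EKL} M. Einsiedler, A. Katok and E. Lindenstrauss, \emph{Invariant measures and the set of exceptions to Littlewood's conjecture}, Ann. of Math. 164 (2006), 513--560.

\bibitem{EL08} M. Einsiedler and E. Lindenstrauss, \emph{On measures invariant under diagonalizable actions: the rank-one case and the general low-entropy method}, J. Mod. Dyn. 2 (2008), 83--128.

\bibitem{EL10} M. Einsiedler and E. Lindenstrauss, \emph{Diagonal actions on locally homogeneous spaces}, in Homogeneous flows, moduli spaces and arithmetic, Clay Math. Proc. 10, Amer. Math. Soc., 2010, 155--241.

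\bibitem{EL15} M. Einsiedler and E. Lindenstrauss, \emph{On measures invariant under tori on quotients of semisimple groups}, Ann. of Math. 181 (2015), 993--1031.

\bibitem{EL23} M. Einsiedler and E. Lindenstrauss, \emph{Rigidity of non-maximal torus actions, unipotent quantitative recurrence, and Diophantine approximations}, preprint (2023).

\bibitem{EMM} A. Eskin, G. Margulis and S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. 147 (1998), 93--141.

\bibitem{KS} A. Katok and R. Spatzier, \emph{Invariant measures for higher-rank hyperbolic abelian actions}, Ergodic Theory Dynam. Systems 16 (1996), 751--778.

\bibitem{Ka} N. M. Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Stud. 124, Princeton Univ. Press, 1990.

\bibitem{KLW} D. Kleinbock, E. Lindenstrauss and B. Weiss, \emph{On fractal measures and Diophantine approximation}, Selecta Math. 10 (2004), 479--523.

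\bibitem{KW} D. Kleinbock and C. Wu, \emph{Simultaneously bounded and dense orbits for commuting Cartan actions}, arXiv:2509.05272.

\bibitem{L} E. Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. 163 (2006), 165--219.

\bibitem{LMMS} E. Lindenstrauss, G. Margulis, A. Mohammadi and N. Shah, \emph{Quantitative behavior of unipotent flows and an effective avoidance principle}, J. Anal. Math. 153 (2024), 1--61.

\bibitem{M} G. A. Margulis, \emph{Problems and conjectures in rigidity theory}, in Mathematics: frontiers and perspectives, Amer. Math. Soc., 2000, 161--174.

\bibitem{MT} G. A. Margulis and G. M. Tomanov, \emph{Invariant measures for actions of unipotent groups over local fields on homogeneous spaces}, Invent. Math. 116 (1994), 347--392.

\bibitem{R} M. Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. 63 (1991), 235--280.

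\bibitem{Sh} N. A. Shah, \emph{Uniformly distributed orbits of certain flows on homogeneous spaces}, Math. Ann. 289 (1991), 315--334.

\bibitem{ST} R. Shi and J. Tseng, \emph{Simultaneous dense and nondense orbits and the space of lattices}, Int. Math. Res. Not. (2015), 11276--11288.

\end{thebibliography}

\end{document}
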